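\documentclass[10pt]{article}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\E{\mathsf E}
\def\Pr{\mathbb P}
\def\Ex{\mathbb E}
\def\eps{\varepsilon}
\DeclareMathOperator{\hgt}{ht}

\title{Solymosi's inequality is sharp only for sets with very few sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Solymosi proved that $|A+A|^2|AA|\geq |A|^{4-o(1)}$ for finite $A\subset\R$. The known power improvements apply when $|A+A|$ is close to $|A|^{4/3}$ or larger. We obtain one in the whole range where it can exist: for every $\eps>0$ there is $c>0$ such that, for large $A$,
\[
|A+A|\geq |A|^{1+\eps}\quad\Longrightarrow\quad |A+A|^2|AA|\geq |A|^{4+c}\,.
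\]
The saving also holds for multiplicative energy, and for two different sets. The proof combines the Konyagin--Shkredov construction with an entropy argument over the places of a number field.
\end{abstract}

\section{Introduction}
For finite sets $A,B$ of numbers we write $A+B$, $AB$ and $A/B$ for the sets of pairwise sums, products and ratios. If $0\notin A\cup B$, their multiplicative energy is
\[
\E^\times(A,B):=\sum_\lambda |A_\lambda|^2\,,\qquad A_\lambda:=\{a\in A:\ \lambda a\in B\}\,.
\]

Erd\H os and Szemer\'edi \cite{ES} conjectured that $\max(|A+A|,|AA|)\geq|A|^{2-o(1)}$. Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} have disproved this over $\R$. For every $\eps\in(0,1)$ they construct arbitrarily large sets with $|A+A|\leq|A|^{1+\eps}$ and $|AA|\leq|A|^{2-c\eps}$, where $c>0$ is absolute. So there is a genuine trade-off between sums and products, and the problem is to locate it.

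Following work of Elekes \cite{El} and of Elekes and Ruzsa \cite{ER}, Solymosi \cite{So} proved the basic restriction on this trade-off. For sets $A,B$ of at most $n$ positive reals,
\begin{equation}\label{e:sol}
\E^\times(A,B)\ll |A+A||B+B|\log n\,,\qquad\text{whence}\qquad |A+A|^2|AA|\geq|A|^{4-o(1)}\,.
\end{equation}
Konyagin and Shkredov \cite{KS1,KS2} showed that \eqref{e:sol} is not sharp when $|A+A|$ and $|AA|$ are both about $|A|^{4/3}$. Their method was developed in \cite{RSS,Sh,RS,Bl,Cu,ZWZ}, and Jia and Shen \cite{JS} have reached the exponent $1.338794$.

These results do not improve \eqref{e:sol} when the sumset is much smaller. Write $|A+A|=K|A|$ and $|AA|=M|A|$. The inequality $K^{694}M^{473}\geq|A|^{391-o(1)}$ of Rudnev and Stevens \cite{RS} beats \eqref{e:sol} only for $K>|A|^{41/126}$, and that of \cite{ZWZ} only for $K>|A|^{34/107}$. For $K=|A|^{1/10}$, say, we know of no earlier power improvement. We show that there is one whenever the energy exceeds its trivial value by a power.

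\begin{theorem}\label{t:energy}
For every $\eps>0$ there is $c>0$ such that, for all large $n$ and all sets $A,B$ of at most $n$ positive reals,
\[
\E^\times(A,B)\leq n^{\eps}|A||B|+n^{-c}\,|A+A||B+B|\,.
\]
\end{theorem}

\begin{theorem}\label{t:sumprod}
For every $\eps>0$ there is $c>0$ such that every large finite $A\subset\R$ with $|A+A|\geq|A|^{1+\eps}$ satisfies
\[
|A+A|^2|AA|\geq|A|^{4+c}\,.
\]
\end{theorem}

The hypothesis is necessary, since $|AA|\leq|A|^2$. Thus $|A+A|^2|AA|=|A|^{4+o(1)}$ holds if and only if $|A+A|=|A|^{1+o(1)}$.

We fall short of improving the exponent for $\max(|A+A|,|AA|)$ itself. Our constant $c$ is effective but very small, and we do not prove the uniform bound $|AA|\geq|A|^{2-o(1)}K^{-2+c}$ with an absolute $c>0$.

The new ingredient is the following statement. It assumes nothing about the additive structure of $A$ or $B$, only about the points on each line through the origin.

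\begin{theorem}\label{t:lines}
For every $\eps>0$ there is $\delta>0$ such that the following holds for large $n$. Let $A,B\subset\C\setminus\{0\}$ have at most $n$ elements. For each $\lambda$ in a set $\Lambda\subseteq B/A$, let $X_\lambda\subseteq A_\lambda$ be contained in a set $V_\lambda\subset\C$ with
\[
|V_\lambda|\leq n\,,\qquad |V_\lambda+V_\lambda|\leq n^\delta|V_\lambda|\,.
\]
Then $\sum_{\lambda\in\Lambda}|X_\lambda|^2\leq n^\eps|A||B|$.
\end{theorem}

Its closest predecessors are the \emph{few sums, many products} theorem of \cite{ER} and Chang's divisor bound for progressions of bounded rank \cite{Ch2}. In those results both factors come from one additively structured set.

\subsubsection*{Organisation of paper}
Sections \ref{s:out1} and \ref{s:out2} describe the proofs informally. Section \ref{s:prelim} states the results we quote and proves two lemmata. Section \ref{s:prop} contains the geometric step. Section \ref{s:main} deduces Theorems \ref{t:energy} and \ref{t:sumprod} from Theorem \ref{t:lines}, which is proved in Section \ref{s:lines}.

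\subsubsection*{Notation}
Constants in $\ll$ and $O(\cdot)$ are absolute, and logarithms are natural. The additive energy $\E(X,Y)$ counts solutions of $x+y=x'+y'$, and $\E(X)=\E(X,X)$. We write $H$ for Shannon entropy, $I$ for mutual information, and $h(\theta)$ for the entropy of an event of probability $\theta$. For $\theta\leq 1/2$ we have $h(\theta)\geq\theta$ and $h(\theta)\geq\theta\log(1/\theta)$.

\subsection{Outline of the proof of Theorem \ref{t:energy}}\label{s:out1}
Solymosi adds points of $A\times B$ lying on neighbouring lines through the origin. Konyagin and Shkredov add points within bunches of $N$ lines. They find that either \eqref{e:sol} improves by a factor of order $N$, or many fibres $A_\lambda$ have nearly maximal additive energy.

Earlier work proceeds from here by showing that $A_\lambda A_\lambda$ or $AA_\lambda$ is large. When $K$ is a small power of $|A|$, the fibres may have only $K^2$ elements, and this gives no contradiction. We instead pass to subsets of the fibres with small doubling and apply Theorem \ref{t:lines} to all of them at once.

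\subsection{Outline of the proof of Theorem \ref{t:lines}}\label{s:out2}
Choose a random point $(a,b)$ of the configuration and put $\lambda=b/a$. The theorem reduces to the inequality
\[
H(a\mid\lambda)\leq I(a;b)+o(\log n)\,.
\]
We move the configuration into a number field and learn about $(a,b)$ through a sequence of questions. Each asks whether one coordinate is unusually large, or unusually small, at some place. There are three contributions to $H(a\mid\lambda)$.

Some questions concern rare deviations. Such a deviation of $a$ must show up in $\lambda$ or in $b$, so its contribution is essentially paid for by $I(a;b)$.

Other questions split a fibre into two comparable parts, one inside a ball and one well outside it. A set with very few sums admits only $o(\log n)$ successive splits of this kind, on average.

When no questions remain, $a$ is usually known up to a factor of bounded height. A set with very few sums contains only $n^{o(1)}$ such candidates.

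The use of valuations in this subject goes back to Chang \cite{Ch1} and Bourgain and Chang \cite{BC}. P\'alv\"olgyi and Zhelezov \cite{PZ} organised valuations into decision trees, and Mudgal \cite{Mu} applied the weak polynomial Freiman--Ruzsa theorem to sum-product questions. Our accounting of information along a tree is standard in communication complexity. Random grids replace residue classes at the infinite places, as in Lu \cite{Lu}.

\section{Preliminaries}\label{s:prelim}
We quote two results. In both, $K\geq2$ and $C$ is an absolute constant.

\smallskip\noindent\emph{Balog--Szemer\'edi--Gowers} \cite[Section 2.5]{TV}. If $\E(X)\geq|X|^3/K$, then there is $X'\subseteq X$ with $|X'|\geq K^{-C}|X|$ and $|X'+X'|\leq K^C|X'|$.

\smallskip\noindent\emph{Weak polynomial Freiman--Ruzsa} \cite[Theorem 1.3]{GGMT}. If $V\subset\Z^D$ is finite and $|V+V|\leq K|V|$, then there is $V'\subseteq V$ with $|V'|\geq K^{-C}|V|$ whose affine span has dimension at most $C\log K$.

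\smallskip
Let $\F$ be a number field. For a place $v$ above $p\leq\infty$, let $|\cdot|_v$ extend the usual absolute value $|\cdot|_p$ of $\Q$, and put $w_v=[\F_v:\Q_p]/[\F:\Q]$. The places above each $p$ have total weight $1$. The Weil height of $x\neq0$ is
\[
\hgt(x)=\sum_vw_v\log^+|x|_v=\tfrac12\sum_vw_v\big|\log|x|_v\big|\,.
\]
It satisfies $\hgt(1/x)=\hgt(x)$ and $\hgt(x-x')\leq\hgt(x)+\hgt(x')+\log2$.

\begin{lemma}\label{l:height}
Let $V\subset\F$ be finite with $|V+V|\leq K|V|$, where $K\geq2$. For $T\geq1$, at most $K^{O(T)}$ nonzero elements of $V$ have height at most $T$.
\end{lemma}

\begin{proof}
The group generated by $V$ is free abelian, so the weak polynomial Freiman--Ruzsa theorem provides a subset $V'$. Since $|V+V'|\leq K^{C+1}|V'|$, Ruzsa's covering lemma covers $V$ by at most $K^{C+1}$ translates of $V'-V'$. Each translate spans a $\Q$-vector space of dimension $O(\log K)$. It therefore suffices to prove $|Y|\leq e^{O(Td)}$ for a finite set $Y$ of nonzero elements of height at most $T$ in a $d$-dimensional space $W\subseteq\F$. Assume $|Y|\geq2$.

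Take distinct $x,x'\in Y$ and a uniformly random embedding $\sigma:\F\to\C$. We have $\hgt(1/(x-x'))\leq3T$. By Markov's inequality, with probability at least $1-\frac1{10}-\frac1{10}-\frac3{10}=\frac12$,
\[
|\sigma x|,\,|\sigma x'|\leq e^{10T}\qquad\text{and}\qquad|\sigma x-\sigma x'|\geq e^{-10T}\,.
\]
In that case $x$ and $x'$ are separated by one of the conditions $\operatorname{Re}\sigma z>t$ or $\operatorname{Im}\sigma z>t$, where $t$ is a multiple of $e^{-10T}/2$ with $|t|\leq e^{10T}$. These conditions define $O(e^{20T})$ half-spaces in $W\otimes\R\cong\R^d$.

By the union bound, some choice of $\lceil2\log_2|Y|\rceil$ embeddings separates all pairs in $Y$. So the points of $Y$ lie in different cells of an arrangement of $m\ll e^{20T}\log|Y|$ hyperplanes, which we may shift slightly to avoid $Y$. There are at most $\sum_{i\leq d}\binom mi\leq(e(1+m/d))^d$ cells. Hence $y=d^{-1}\log|Y|$ satisfies $y\leq1+\log(1+O(e^{20T}y))$, and so $y\ll T$.
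\end{proof}

\begin{lemma}\label{l:rare}
Let $E\subseteq E_1\cup E_2$ be events with $\Pr(E)=\theta>0$ and $\Pr(E_1),\Pr(E_2)\leq256\,\theta$. Then
\[
H(1_E\mid1_{E_1})\leq I(1_E;1_{E_2})+O(\theta)\,.
\]
\end{lemma}

\begin{proof}
Put $\theta_i=\Pr(E\setminus E_i)$. The two events $E\setminus E_i$ are disjoint, so $\theta_1+\theta_2\leq\theta$. The indicators of $E\cap E_i$ and $E\setminus E_i$ determine $1_E$. Therefore
\[
H(1_E\mid1_{E_i})\leq\Pr(E_i)\log2+\theta_i\log(e/\theta_i)\leq\theta_i\log(1/\theta)+O(\theta)\,,
\]
where we used $x\log(e/x)\leq1$ for $x=\theta_i/\theta$. Adding the two inequalities gives
\[
H(1_E\mid1_{E_1})+H(1_E\mid1_{E_2})\leq H(1_E)+O(\theta)\,.\qedhere
\]
\end{proof}

A \emph{decision tree} for a finitely supported random variable is a finite rooted tree whose nodes are events of positive probability determined by that variable. The root is the sure event, and the children of an inner node partition it. We think of each inner node as a question and of its children as the answers.

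For a function $g$ on the inner nodes, $\sum_\omega\Pr(\omega)g(\omega)$ is the expected sum of $g$ along the path to a leaf. If $\Phi\geq0$ is a function on the nodes, then telescoping gives
\begin{equation}\label{e:tele}
\Phi(\omega)-\Ex[\Phi(\text{child})\mid\omega]\geq g(\omega)\ \text{ for all inner }\omega\quad\Longrightarrow\quad\sum_\omega\Pr(\omega)g(\omega)\leq\Phi(\text{root})\,.
\end{equation}

\section{Proposition \ref{p:bunch}}\label{s:prop}
This step is due to Konyagin and Shkredov \cite{KS1}; see also \cite[Proposition 1]{RS}. We include a proof of the version we need.

\begin{proposition}\label{p:bunch}
Let $A,B$ be finite sets of positive reals and let $N\geq2$ be an integer. Let $|\Lambda|\geq2N$, and for each $\lambda\in\Lambda$ let $Y_\lambda\subseteq A_\lambda$ have exactly $\tau\geq 1$ elements. Then either
\[
|\Lambda|\tau^2\leq22\,|A+A||B+B|/N\,,
\]
or $\E(Y_\lambda)\geq\tau^3/N^4$ for at least half of the slopes $\lambda\in\Lambda$.
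\end{proposition}

\begin{proof}
Suppose that $\E(Y_\lambda)<\tau^3/N^4$ for more than half of the slopes. Order these slopes and form at least $|\Lambda|/(4N)$ disjoint bunches of $N$ consecutive ones.

Fix a bunch $\lambda_1<\dots<\lambda_N$. Write $Y_i=Y_{\lambda_i}$ and $P_i=\{(a,\lambda_ia):a\in Y_i\}$. For $i\neq j$ the set $P_i+P_j$ consists of $\tau^2$ points of $(A+A)\times(B+B)$. Their slopes lie between $\lambda_1$ and $\lambda_N$, so different bunches produce different points.

Let $\{i,j\}\neq\{k,l\}$ be two pairs, labelled so that $k\notin\{i,j\}$. Apply the linear form $y-\lambda_kx$ to a common point of $P_i+P_j$ and $P_k+P_l$. This gives
\[
\beta_ia_i+\beta_ja_j=\beta_la_l\,,\qquad\beta_t:=\lambda_t-\lambda_k\neq0\,,
\]
with the three variables in $Y_i,Y_j,Y_l$ respectively. The pair $(a_i,a_j)$ determines the point. Two applications of Cauchy--Schwarz bound the number of common points by
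\[
\tau^{1/2}\,\E(\beta_iY_i,\beta_jY_j)^{1/2}\leq\tau^{1/2}\big(\E(Y_i)\E(Y_j)\big)^{1/4}<\tau^2/N^2\,.
\]
With $m=\binom N2$, inclusion-exclusion shows that the bunch produces at least
\[
m\tau^2-\binom m2\frac{\tau^2}{N^2}\geq\frac34m\tau^2\geq\frac3{16}N^2\tau^2
\]
points. Summing over the bunches gives $|A+A||B+B|\geq\frac3{64}N|\Lambda|\tau^2$.
\end{proof}

\section{Proof of Theorems \ref{t:energy} and \ref{t:sumprod}}\label{s:main}

\begin{proof}[Proof of Theorem \ref{t:energy}]
Let $\delta$ be given by Theorem \ref{t:lines} for $\eps/2$. Take $c>0$ small in terms of $\eps$ and $\delta$, and put $N=\lceil n^{2c}\rceil$. By dyadic pigeonholing there is an integer $\tau\geq1$ such that $\Lambda=\{\lambda:\tau\leq|A_\lambda|<2\tau\}$ satisfies
\[
\E^\times(A,B)\ll|\Lambda|\tau^2\log n\,.
\]
If $|\Lambda|<2N$ we are done, because $\tau^2\leq|A||B|$. Otherwise choose $\tau$ elements of each $A_\lambda$ and apply Proposition \ref{p:bunch}. Its first alternative gives $\E^\times(A,B)\leq n^{-c}|A+A||B+B|$ for large $n$.

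In the second alternative, the Balog--Szemer\'edi--Gowers theorem gives sets $X_\lambda\subseteq A_\lambda$, for at least half of the slopes, with
\[
|X_\lambda|\geq N^{-4C}\tau\,,\qquad|X_\lambda+X_\lambda|\leq N^{4C}|X_\lambda|\leq n^\delta|X_\lambda|\,.
\]
Theorem \ref{t:lines} with $V_\lambda=X_\lambda$ yields $|\Lambda|\tau^2\leq2N^{8C}n^{\eps/2}|A||B|$. Hence $\E^\times(A,B)\leq n^\eps|A||B|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sumprod}]
Let $n=|A|$. Changing signs if necessary, we may assume that the set $A'$ of positive elements of $A$ has size at least $(n-1)/2$. By Cauchy--Schwarz, Theorem \ref{t:energy} and the hypothesis,
\[
\frac{|A'|^4}{|AA|}\leq\E^\times(A',A')\leq n^{2+\eps}+n^{-c}|A+A|^2\leq(n^{-\eps}+n^{-c})|A+A|^2\,.
\]
The theorem follows with any positive constant smaller than $\min(\eps,c)$.
\end{proof}

\section{Proof of Theorem \ref{t:lines}}\label{s:lines}
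Throughout this section $\F$ is a number field and $L$ is a large integer. No constant depends on $\F$. Call a place \emph{low} if it is archimedean or lies above a prime $p\leq L$, and \emph{high} otherwise. The low places have total weight at most $L$.

The first lemma chooses the next question, or tells us to stop.

\begin{lemma}\label{l:question}
Let $(a,b)$ be a finitely supported random pair of nonzero elements of $\F$. At least one of the following holds.

(i) There are reals $\mu_v$, all but finitely many zero, with $\Ex\sum_vw_v\big|\log|a|_v-\mu_v\big|\leq3L^4$.

(ii) There are a place $v$, a radius $\rho>0$, an ordering $(z,z')$ of the two coordinates, and an event $E$ of the form $\{|z|_v>\rho\}$ or $\{|z|_v<\rho\}$, such that $\theta:=\Pr(E)\in(0,1/2]$ and
\begin{equation}\label{e:pay}
H(1_E\mid b/a)\leq I(1_E;z')+O(\theta)\,.
\end{equation}
Moreover, if $v$ is low, then
\begin{equation}\label{e:border}
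\Pr(\rho/L\leq|z|_v\leq L\rho)\leq\theta/L^2\,.
\end{equation}
\end{lemma}

\begin{proof}
For each place $v$ let $\mu_v,\mu_v'$ be medians of $\log|a|_v$ and $\log|b|_v$. Put $x=\log|a|_v-\mu_v$ and $y=\log|b|_v-\mu'_v$, so that $x-y$ is a function of $b/a$. For $t\geq0$ let $G_v(t)\leq1/2$ be the largest of the four probabilities $\Pr(\pm x>t)$, $\Pr(\pm y>t)$. The four cases are symmetric, so at the value of $t$ chosen below we assume that the largest is $\Pr(x>t)$.

Suppose that $G_v(0)>0$ for some high place. Take $t=0$ and
\[
E=\{x>0\}\,,\qquad E_1=\{x-y>0\}\,,\qquad E_2=\{y>0\}\,.
\]
Then $E\subseteq E_1\cup E_2$ and $\Pr(E_i)\leq2\theta$. The event $E_1$ is determined by $b/a$, and $E_2$ by $b$. So Lemma \ref{l:rare} gives \eqref{e:pay}.

Suppose next that $Q:=\sup_{t>0}t^2G_v(t)>L^6$ for some low place. Choose $t$ with $t^2G_v(t)>Q/2$. Then $t>L^3$ and
\[
G_v(t/8)\leq64Q/t^2\leq128\,G_v(t)\,.
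\]
If $s\in[t/2,t]$ and $|x-s|\leq\log L$, then $x>t/8$. Averaging over $s$ in this interval, we find a value with
\[
\Pr(|x-s|\leq\log L)\leq128\,G_v(t)\cdot\frac{4\log L}{t}\leq\frac{G_v(t)}{L^2}\,.
\]
Take
\[
E=\{x>s\}\,,\qquad E_1=\{x-y>t/4\}\,,\qquad E_2=\{y>t/4\}\,.
\]
Since $\theta\geq G_v(t)$, we have \eqref{e:border} with $\rho=e^{\mu_v+s}$. Also $E\subseteq E_1\cup E_2$ and $\Pr(E_i)\leq2G_v(t/8)\leq256\,\theta$. Lemma \ref{l:rare} again gives \eqref{e:pay}.

In the remaining case $x=0$ at every high place, and at every low place
\[
\Ex|x|\leq2\int_0^\infty\min(1/2,L^6/t^2)\,dt\leq3L^3\,.
\]
Summing with the weights $w_v$ gives (i).
\end{proof}

Let $q$ be a random element of $\F$. An inner node of a decision tree for $q$ is a \emph{$(\gamma,L)$-split} if it has the following properties, where probabilities are conditional on the node.
\begin{itemize}
\item It asks whether $q$ lies in a ball $D$ of the form $\{|z|_v<\rho\}$ or $\{|z|_v\leq\rho\}$.
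\item Both answers have probability at least $\gamma$.
\item If $v$ is low, then $\Pr(\rho/L\leq|q|_v\leq L\rho)\leq1/L$.
\end{itemize}

\begin{lemma}\label{l:splits}
For all $\gamma,\eta\in(0,1/2)$ there are $L_0$ and $\delta_0>0$ such that the following holds for $L\geq L_0$. Let $V\subset\F$ satisfy $|V|\leq n$ and $|V+V|\leq n^{\delta_0}|V|$. For any random element $q$ of $V$ and any decision tree for $q$, the expected number of $(\gamma,L)$-splits on the path is at most $\eta\log n$.
\end{lemma}

\begin{proof}
Fix $\alpha\in(0,1/10)$ with $\gamma\log(1/(3\alpha))\geq2/\eta$. Let $X$ be uniform on $V$ and independent of $q$. We enlarge the tree to one for $(q,X)$ by inserting questions about $X$ after certain splits. Every node of the new tree has the form $\omega\cap\{X\in U\}$, with $\omega$ an old node and $U\subseteq V$. At such a node $X$ is uniform on $U$ and independent of $q$, and $q$ has the same law as at $\omega$. We use the two potentials
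\[
\Phi=\log|U|\,,\qquad\Psi=I(q;X+q\mid\text{node})\,.
\]
At the root, $\Phi\leq\log n$ and $\Psi=H(X+q)-H(X)\leq\delta_0\log n$. A question about $q$ leaves $\Phi$ unchanged. By the chain rule, it lowers the expectation of $\Psi$ by $I(\text{answer};X+q\mid\text{node})\geq0$.

\smallskip\noindent\emph{Cells.} Consider a split with ball $D$. If $v$ is finite, partition $\F$ into the cosets of $D$. If $v$ is archimedean, embed $\F$ in $\C$ accordingly and use a randomly translated grid of half-open squares of side $\rho$. In either case let $k(z-z')$ be the probability that $z$ and $z'$ share a cell. Thus, respectively,
\[
k=1_D\qquad\text{or}\qquad k(z)=(1-|\operatorname{Re}z|/\rho)_+(1-|\operatorname{Im}z|/\rho)_+\,.
\]
The function $k$ is even and positive definite. Hence so is $f(z):=\Ex\,k(X-X'+z)$, where $X,X'$ are independent and uniform on $U$.

Call a value $u$ of $q$ \emph{borderline} if $v$ is low and $\rho/L\leq|u|_v\leq L\rho$. Given either answer, $q$ is borderline with probability at most $1/(\gamma L)$. For a value $u$ that is not borderline, and every $z\in\F$, we have:
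\begin{itemize}
\item[(a)] if $u\in D$, then $|k(z+u)-k(z)|\leq2/L$;
\item[(b)] if $u\notin D$, then $k(z+ju)\neq0$ for at most one integer $j\in[0,L)$.
\end{itemize}
Part (a) follows from the formula for $k$. For (b), let $0<j<L$. At a high place $|j|_v=1$, and at a finite low place $|j|_v>1/L$, so in both cases $ju\notin D$. At an archimedean place $|ju|_v>L\rho$, which exceeds the diameter of the support of $k$.

\smallskip\noindent\emph{Splits with $f(0)\geq\alpha$.} Here we insert no question, and show that $\Psi$ falls. By positive definiteness there are vectors $e_z$ in a Hilbert space with $\langle e_z,e_{z'}\rangle=f(z-z')$. Let $u$ be as in (b). Put $J=\lceil4/\alpha\rceil$, which we may assume is at most $L$, and $d=\|e_u-e_0\|$. By (b) we have $\|\sum_{0\le j<J}e_{ju}\|^2\leq J$. Also $\|e_{ju}-e_0\|\leq jd$. Therefore
\[
J\sqrt\alpha\leq J\|e_0\|\leq\sqrt J+J^2d/2\,.
\]
It follows that $d\geq\sqrt\alpha/J$, and so $f(0)-f(u)=d^2/2\geq\alpha^3/50$. Together with (a), this gives for large $L$
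\[
\Ex[f(q)\mid q\in D]-\Ex[f(q)\mid q\notin D]\geq\frac{\alpha^3}{50}-\frac4{\gamma L}\geq\frac{\alpha^3}{100}=:\Delta\,.
\]
These are the conditional means of $g(X+q)$, where $g(s)=\Ex\,k(s-X')\in[0,1]$. So the two conditional laws of $X+q$ are at total variation distance at least $\Delta$. Pinsker's inequality yields
\begin{equation}\label{e:gain}
I(\text{answer};X+q\mid\text{node})\geq2\,\Pr(q\in D)\,\Pr(q\notin D)\,\Delta^2\geq\gamma\Delta^2\,.
\end{equation}

\smallskip\noindent\emph{Splits with $f(0)<\alpha$.} If the answer is $q\in D$, we insert a question asking for the cell $Z$ containing $X$. In the archimedean case we must first fix the grid. On average over grids, $X$ and $X'$ share a cell with probability $f(0)<\alpha$. Given $q\in D$, the points $X$ and $X+q$ lie in different cells with average probability at most $3/(\gamma L)$, by (a). Markov's inequality provides a grid for which these two probabilities are at most $3\alpha$ and $9/(\gamma L)$.

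The inserted question lowers the expectation of $\Phi$ by $H(Z)\geq\log(1/(3\alpha))$. It raises the expectation of $\Psi$ by at most $H(Z\mid X+q)$, because
\[
I(q;X+q\mid Z)\leq I(q;X+q)+H(Z\mid X+q)\,.
\]
At a finite place $H(Z\mid X+q)=0$. At an archimedean place $|q|_v\leq\rho$, so $Z$ is the cell of $X+q$ or one of its eight neighbours. Fano's inequality then gives $H(Z\mid X+q)\leq\zeta$, where $\zeta=\zeta(\gamma,L)\to0$ as $L\to\infty$.

\smallskip\noindent\emph{Counting.} Let $N_1$ and $N_2$ be the expected numbers of splits of the first and second kinds, and $N_3$ the expected number of inserted questions. Then $N_3\geq\gamma N_2$. Applying \eqref{e:tele} to $\Phi$, and to $\Psi$ with \eqref{e:gain}, gives
\[
N_3\log(1/(3\alpha))\leq\log n\,,\qquad\gamma\Delta^2N_1\leq\delta_0\log n+\zeta N_3\,.
\]
The first inequality gives $N_2\leq\frac\eta2\log n$ and $N_3\leq\log n$. The second gives $N_1\leq\frac\eta2\log n$ once $\delta_0$ and $\zeta$ are at most $\eta\gamma\Delta^2/4$.
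\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lines}]
\emph{Reduction to a number field.} Consider the $\Q$-algebra generated by $A$, $B$, the sets $V_\lambda$, the inverses of the elements of $A\cup B$, and the inverses of all nonzero differences within each of $A$, $B$, $\Lambda$ and $V_\lambda$. By the Nullstellensatz, its quotient by a maximal ideal is a number field $\F$. The quotient map is injective on each of these sets, keeps the elements of $A\cup B$ nonzero, and does not enlarge sumsets. So we may assume that all our sets lie in $\F$.

\smallskip\noindent\emph{Reduction to entropy.} At the cost of a factor $O(\log n)$, assume that $\tau\leq|X_\lambda|<2\tau$ for all $\lambda\in\Lambda$, with $\tau\geq1$. Let $(a,b)$ be uniform on
\[
P=\{(x,\lambda x):\ \lambda\in\Lambda,\ x\in X_\lambda\}\,.
\]
From now on $\lambda=b/a$ is a random variable. We have $H(a\mid\lambda)\geq\log\tau$ and $I(a;b)\leq\log(|A||B|/|P|)$. The sum to be estimated is at most $2\tau|P|$. It therefore suffices to prove, for any fixed $\eta\in(0,1/2)$ and small enough $\delta$, that
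\begin{equation}\label{e:goal}
H(a\mid\lambda)\leq I(a;b)+O(\eta\log n)\,.
\end{equation}

Choose parameters in the following order. Put $\theta_0=e^{-1/\eta}$, and take $\gamma\in(0,1/2)$ with $h(\gamma)\leq\eta\theta_0$. Let $L_0,\delta_0$ come from Lemma \ref{l:splits}, and take a large integer $L\geq\max(L_0,1/\eta)$. Finally put $T=3L^4/\eta$ and $\delta=\min(\delta_0,\eta/T)$.

\smallskip\noindent\emph{The tree.} Build a decision tree for $(a,b)$ by applying Lemma \ref{l:question} to the conditional law at each node $\omega$. If (i) holds, then $\omega$ is a leaf. Otherwise ask whether the event $E_\omega$ from (ii) occurs. Write $\theta_\omega$ for its conditional probability and $z'_\omega$ for the coordinate it does not involve. Each question splits the support properly, so the tree is finite.

Let $\ell$ be the leaf reached. The chain rule gives
\begin{align}
\sum_\omega\Pr(\omega)\,h(\theta_\omega)&=H(\ell)\leq2\log n\,,\label{e:c1}\\
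\sum_\omega\Pr(\omega)\,H(1_{E_\omega}\mid\lambda,\omega)&=H(\ell\mid\lambda)\,,\label{e:c2}\\
\sum_\omega\Pr(\omega)\,I(1_{E_\omega};z'_\omega\mid\omega)&\leq I(a;b)\,.\label{e:c3}
\end{align}
For \eqref{e:c3}, apply \eqref{e:tele} to the potential $I(a;b\mid\omega)$. Since $E_\omega$ is determined by one coordinate, the expected fall of this potential is exactly $I(1_{E_\omega};z'_\omega\mid\omega)$.

\smallskip\noindent\emph{Nodes with $\theta_\omega<\theta_0$.} For these nodes $\theta_\omega\leq\eta\,h(\theta_\omega)$. By \eqref{e:pay}, \eqref{e:c1} and \eqref{e:c3}, they contribute at most $I(a;b)+O(\eta\log n)$ to \eqref{e:c2}.

\smallskip\noindent\emph{Nodes with $\theta_\omega\geq\theta_0$.} By \eqref{e:c1}, the expected number of these on the path is at most $2\theta_0^{-1}\log n$. Fix a value of $\lambda$. Then $b=\lambda a$, so our tree becomes a decision tree for the random element $a$ of $V_\lambda$. Each question asks whether $a$ lies in a ball about zero. We divide the pairs $(\omega,\lambda)$ into three classes, using probabilities conditional on both.
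\begin{itemize}
\item One answer has probability less than $\gamma$. These pairs contribute at most $2h(\gamma)\theta_0^{-1}\log n\leq2\eta\log n$ to \eqref{e:c2}.
\item The place is low and the event in \eqref{e:border} has probability greater than $1/L$. By Markov's inequality, given $\omega$, such values of $\lambda$ have probability at most $\theta_\omega/L$. By \eqref{e:c1}, these pairs contribute at most $2L^{-1}\log n\leq2\eta\log n$.
\item In all other cases the node is a $(\gamma,L)$-split for $a$. Lemma \ref{l:splits}, applied for each $\lambda$, bounds their contribution by $\eta\log n$.
\end{itemize}
Altogether,
\begin{equation}\label{e:leaf}
H(\ell\mid\lambda)\leq I(a;b)+O(\eta\log n)\,.
\end{equation}

\smallskip\noindent\emph{The leaves.} Each leaf comes with numbers $\mu_v$ from Lemma \ref{l:question}(i). Call a value of $a$ \emph{central} for that leaf if $\sum_vw_v\big|\log|a|_v-\mu_v\big|\leq T$. By Markov's inequality, $a$ is central for $\ell$ with probability at least $1-\eta$.

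Any two central values $a,a_0$ for the same leaf satisfy $\hgt(a/a_0)\leq T$. Lemma \ref{l:height}, applied to $a_0^{-1}V_\lambda$, shows that for given $\lambda$ and $\ell$ there are at most $n^{O(\delta T)}\leq n^{O(\eta)}$ central values. Hence
\[
H(a\mid\lambda,\ell)\leq\log2+\eta\log n+O(\eta\log n)\,.
\]
Since $H(a\mid\lambda)\leq H(\ell\mid\lambda)+H(a\mid\lambda,\ell)$, this and \eqref{e:leaf} prove \eqref{e:goal} for large $n$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bl} T. F. Bloom, \emph{Control and its applications in additive combinatorics}, arXiv:2501.09470.
\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.
\bibitem{BC} J. Bourgain and M.-C. Chang, \emph{On the size of $k$-fold sum and product sets of integers}, J. Amer. Math. Soc. 17 (2004).
\bibitem{Ch1} M.-C. Chang, \emph{The Erd\H os--Szemer\'edi problem on sum set and product set}, Ann. of Math. 157 (2003).
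\bibitem{Ch2} M.-C. Chang, \emph{Factorization in generalized arithmetic progressions and application to the Erd\H os--Szemer\'edi sum-product problems}, Geom. Funct. Anal. 13 (2003).
\bibitem{Cu} A. Cushman, \emph{A note on the sum-product problem and the convex sumset problem}, arXiv:2512.13849.
\bibitem{El} G. Elekes, \emph{On the number of sums and products}, Acta Arith. 81 (1997).
\bibitem{ER} G. Elekes and I. Z. Ruzsa, \emph{Few sums, many products}, Studia Sci. Math. Hungar. 40 (2003).
\bibitem{ES} P. Erd\H os and E. Szemer\'edi, \emph{On sums and products of integers}, Studies in Pure Mathematics, Birkh\"auser, 1983.
\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. 201 (2025).
\bibitem{JS} X. Jia and J. Shen, \emph{Bounds for the real sum-product exponent}, arXiv:2612.49722.
\bibitem{KS1} S. V. Konyagin and I. D. Shkredov, \emph{On sum sets of sets having small product set}, Proc. Steklov Inst. Math. 290 (2015).
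\bibitem{KS2} S. V. Konyagin and I. D. Shkredov, \emph{New results on sums and products in $\R$}, Proc. Steklov Inst. Math. 294 (2016).
\bibitem{Lu} Z. Lu, \emph{Distinct dot products and the multiplicative rank of directions}, arXiv:2612.19107.
\bibitem{Mu} A. Mudgal, \emph{An Elekes--R\'onyai theorem for sets with few products}, Int. Math. Res. Not. (2024).
\bibitem{PZ} D. P\'alv\"olgyi and D. Zhelezov, \emph{Query complexity and the polynomial Freiman--Ruzsa conjecture}, Adv. Math. 392 (2021).
\bibitem{RSS} M. Rudnev, I. D. Shkredov and S. Stevens, \emph{On the energy variant of the sum-product conjecture}, Rev. Mat. Iberoam. 36 (2020).
\bibitem{RS} M. Rudnev and S. Stevens, \emph{An update on the sum-product problem}, Math. Proc. Cambridge Philos. Soc. 173 (2022).
\bibitem{Sh} G. Shakan, \emph{On higher energy decompositions and the sum-product phenomenon}, Math. Proc. Cambridge Philos. Soc. 167 (2019).
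\bibitem{So} J. Solymosi, \emph{Bounding multiplicative energy by the sumset}, Adv. Math. 222 (2009).
\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.
\bibitem{ZWZ} K. Zhang, Y. Wang and Y. Zeng, \emph{A refined sum-product estimate via higher energies}, arXiv:2609.25711.
\end{thebibliography}

\end{document}
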